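\documentclass[a4paper]{amsart}
\usepackage{amsmath, amsfonts, amssymb, amsthm}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem*{shadowing}{Shadowing Theorem}
\newtheorem*{counting}{Counting Theorem}
\newtheorem*{uniqueness}{Uniqueness Theorem}
\newtheorem*{quotient}{Quotient Theorem}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{construction}[theorem]{Construction}
\theoremstyle{remark}
\newtheorem{example}{Example}

\newcommand{\bR}{\mathbb{R}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\dd}{\partial^2 G}

\title{Quasigeodesic flows and essential geodesics}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $M$ be a closed manifold, of any dimension, whose fundamental group is non-elementary hyperbolic. We show that each homotopy class of quasigeodesic flows on $M$ determines a closed family of geodesics, described by a finite graph, that is shadowed by every flow in the class. This family always contains exponentially many closed geodesics. In dimension three it follows that a homotopy class contains at most one pseudo-Anosov flow up to isotopy, as conjectured by Calegari. The same method shows that the quotient of a hyperbolic group by a normal subgroup of type $F_\infty$ is hyperbolic.
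\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}
\subsection{Background and motivation}
A flow on a closed manifold is \emph{quasigeodesic} if its orbits lift to quasigeodesics in the universal cover. When the fundamental group is hyperbolic this is an open condition, and one would like to know which part of the dynamics survives all deformations through such flows.

For closed hyperbolic 3-manifolds Calegari proposed an answer: every quasigeodesic flow should have closed orbits, and its homotopy class should contain a pseudo-Anosov flow, unique up to isotopy (see \cite{Calegari} and the introduction to \cite{Frankel13}). Frankel compactified the orbit space by Calegari's universal circle and found closed orbits whenever the circle action is not M\"obius-like \cite{Frankel13}. He later removed this hypothesis \cite{Frankel18}. Frankel and Landry then showed that every quasigeodesic flow has a closed invariant subset that is orbit semiconjugate to a quasigeodesic pseudo-Anosov flow \cite{FL}. They leave open both uniqueness and the existence of a path between the two flows.

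All of this work rests on the fact that the orbit space is a plane. Its tools are separation properties of planar continua and circular orders on their ends, and these have no counterpart in higher dimensions.

In this paper we replace them by a homology group attached to each point at infinity. This group is unchanged by deformations of the flow and is computed by a finite automaton. The resulting theory applies in every dimension and to every non-elementary hyperbolic fundamental group.

\subsection{Statement of results}
Let $M$ be a closed connected smooth manifold, and suppose that $G=\pi_1(M)$ is a non-elementary hyperbolic group. Write $\dd$ for the space of ordered pairs of distinct points in the boundary of $G$, which we think of as the space of geodesics. An element $g$ of infinite order has an axis $(g^-,g^+)\in\dd$. A quasigeodesic flow \emph{shadows} $(\eta,\xi)\in\dd$ if some lifted orbit runs from $\eta$ to $\xi$. Two quasigeodesic flows are \emph{homotopic} if they are joined by a path of quasigeodesic flows.

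\begin{shadowing}
Each quasigeodesic flow $\Phi$ on $M$ determines a closed $G$-invariant set $\Lambda(\Phi)\subset\dd$ with the following properties.
\begin{enumerate}
\item $\Phi$ shadows every element of $\Lambda(\Phi)$.
\item Homotopic flows determine the same set.
\item There is a finite directed graph with edges labelled by elements of $G$ such that $\Lambda(\Phi)$ consists of the pairs $(\lim_{i\to-\infty}g_i,\lim_{i\to\infty}g_i)$, where $(g_i^{-1}g_{i+1})_{i\in\bZ}$ is the sequence of labels along a bi-infinite path.
\item There are $g,h\in G$ generating a free semigroup such that $\Lambda(\Phi)$ contains the axis of every nontrivial positive word in $g$ and $h$.
\end{enumerate}
\end{shadowing}

We call the elements of $\Lambda(\Phi)$ \emph{essential geodesics}. For a quasigeodesic pseudo-Anosov flow on a hyperbolic 3-manifold, every orbit is essential (Proposition~\ref{prop:pA}). So $\Lambda(\Phi)$ takes the place of the pseudo-Anosov representative in general.

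In dimension three, a shadowed axis yields a closed orbit by Brouwer's plane translation theorem. The Shadowing Theorem therefore contains the main theorem of \cite{Frankel18}, with a short new proof. In higher dimensions a shadowed axis yields a compact invariant set, and this cannot always be improved to a closed orbit (Example~\ref{ex:none}).

Our second result bounds the number of essential closed geodesics from below, independently of the flow.

\begin{counting}
Let $M_0$ be a closed Riemannian $n$-manifold, $n\geq2$, with sectional curvature at most $-1$. Let $f:M\to M_0$ be a map that is an isomorphism on $\pi_1$ and a surjection on $H_n(\,\cdot\,;\bZ/2)$; for instance, $M=M_0$. For a quasigeodesic flow $\Phi$ on $M$, let $\nu(L)$ be the number of essential primitive closed geodesics in $M_0$ of length at most $L$. Then
\[ \limsup_{L\to\infty}\frac{\log \nu(L)}{L}\geq\frac{n-1}{2}. \]
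\end{counting}

If $M_0$ is hyperbolic, the set of all closed geodesics has growth rate $n-1$. So every quasigeodesic flow shadows at least about the square root of their number.

Our third result is the uniqueness assertion in Calegari's conjecture.

\begin{uniqueness}
Let $\Psi_1$ and $\Psi_2$ be homotopic quasigeodesic pseudo-Anosov flows on a closed orientable hyperbolic 3-manifold. Then a homeomorphism isotopic to the identity takes the unoriented orbits of $\Psi_1$ to those of $\Psi_2$.
\end{uniqueness}

The basic examples of quasigeodesic flows are transverse to fibrations over the circle. Our method also applies to the lifts of a geodesic ray in the base of a more general fibration, where it gives a purely group-theoretic result. Recall that a group has \emph{type $F_m$} if it has a classifying space with finite $m$-skeleton, and \emph{type $F_\infty$} if it has one with finitely many cells in each dimension.

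\begin{quotient}
If $G$ is a hyperbolic group and $N$ is a normal subgroup of type $F_\infty$, then $G/N$ is hyperbolic.
\end{quotient}

In particular, if a closed negatively curved manifold fibers over a closed aspherical manifold, then the base has hyperbolic fundamental group. Mosher proved the theorem when $N$ is itself hyperbolic \cite{Mosher96}, using the boundary of $N$. That hypothesis is a real restriction, since Italiano, Martelli and Migliorini found a hyperbolic group with a non-hyperbolic normal subgroup that has a finite classifying space \cite{IMM}. Our hypothesis cannot be weakened to $F_m$ for any fixed $m$. Every finitely presented group arises as $G/N$ with $N$ finitely generated \cite{Rips}, and for each $m$ there are examples with $N$ of type $F_m$ and $G/N=\bZ^2$ \cite{LIP}.

\subsection{Future directions}
Two natural statements are not proved here. The first is that every homotopy class of quasigeodesic flows on a closed hyperbolic 3-manifold does contain a pseudo-Anosov flow. The second is the following.

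\begin{conjecture}
Every quasigeodesic flow on a closed hyperbolic manifold, of any dimension, has a closed orbit.
\end{conjecture}

We find closed geodesics at which a certain homology group is nonzero. The conjecture seems to require a nonzero Lefschetz number, and we cannot rule out cancellation between even and odd degrees. It may also be vacuous above dimension three: we know of no quasigeodesic flow on a closed real hyperbolic manifold of higher dimension.

\subsection{Acknowledgements}
This paper borrows several ideas. The use of the fibers of the endpoint maps as stable and unstable leaves is due to Calegari \cite{Calegari}. The idea of closing up a recurrent, topologically essential orbit by coarse hyperbolicity is Frankel's \cite{Frankel18}. Parts (1) and (2) of the Shadowing Theorem are modelled on Handel's global shadowing theorem \cite{Handel}. Our homology groups are a version of the Conley index \cite{Conley}. The finite graph follows the usual symbolic codings of hyperbolic groups \cite{CP}, and Lemma~\ref{lem:finite} is a classical argument of Wilder \cite{Wilder}. The Uniqueness Theorem relies on the classification theorem of Barthelm\'e, Frankel and Mann \cite{BFM}.

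\section{Quasigeodesics and flows}
\subsection{Quasigeodesics}
\begin{definition}
A map $\gamma$ from an interval in $\bR$ or $\bZ$ to a metric space is a \emph{$(k,\epsilon)$-quasigeodesic} if for all $s,t$,
\[ |s-t|/k-\epsilon\leq d(\gamma(s),\gamma(t))\leq k|s-t|+\epsilon. \]
\end{definition}

Let $G$ be a non-elementary hyperbolic group and let $S$ be its boundary. This is a compact, perfect, finite-dimensional metrizable space, on which $G$ acts minimally with finite kernel. We fix a metric on $S$. The following facts hold in any proper geodesic space on which $G$ acts properly and cocompactly by isometries; see \cite{BH, CDP, KB}.

\begin{itemize}
\item (Morse lemma.) A $(k,\epsilon)$-quasigeodesic is at uniformly bounded Hausdorff distance from any geodesic with the same endpoints. Consequently, if two $(k,\epsilon)$-quasigeodesic rays start in a given bounded set and are within a given distance at time $t$, then the distance between their endpoints in $S$ tends to zero uniformly as $t\to\infty$.
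\item (Local-to-global principle.) Given $k,\epsilon$ there are $L,k',\epsilon'$ such that a path is a $(k',\epsilon')$-quasigeodesic whenever it is a $(k,\epsilon)$-quasigeodesic on each interval of length $L$.
\item (Convergence property.) Any sequence of distinct elements of $G$ has a subsequence with $g_i\to\zeta\in S$ and $g_i^{-1}\to\zeta'\in S$. The maps $g_i$ then converge to $\zeta$ uniformly on compact subsets of $S\setminus\{\zeta'\}$.
\end{itemize}

\subsection{Quasigeodesic flows}
Let $M$ be a closed connected smooth manifold with $\pi_1(M)=G$, and let $X$ be its universal cover with a lifted Riemannian metric. A flow is a continuous action of $\bR$. We use the same letter for a flow on $M$ and its lift to $X$, and call the lifted orbits \emph{flowlines}. Flows are topologized by uniform convergence on $M\times[-1,1]$.

\begin{definition}
A flow $\Phi$ on $M$ is \emph{quasigeodesic} if there are $k,\epsilon$ such that every flowline is a $(k,\epsilon)$-quasigeodesic.
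\end{definition}

On a closed hyperbolic 3-manifold the uniformity of the constants is automatic \cite[Lemma 3.10]{Calegari}.

\begin{example}
Any flow transverse to a fibration of $M$ over the circle is quasigeodesic. So is some flow on each closed oriented hyperbolic 3-manifold with positive first Betti number \cite{FM}.
\end{example}

\begin{example}
If $M_0$ is closed and negatively curved of dimension at least three, then the geodesic flow on $T^1M_0$ is quasigeodesic, as are all nearby flows. If $M_0$ has odd dimension, then $T^1M_0\to M_0$ has a section and so satisfies the hypotheses of the Counting Theorem.
\end{example}

\begin{example}\label{ex:none}
Take the suspension of a pseudo-Anosov map, and form its product with a Hopf flow on $S^3$ whose period is incommensurable with the periods of all closed orbits of the suspension. This is a quasigeodesic flow with no closed orbits on a closed 6-manifold with hyperbolic fundamental group.
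\end{example}

A quasigeodesic flow has \emph{endpoint maps} $e^\pm:X\to S$, which are $G$-equivariant and constant on flowlines. We set $e=(e^-,e^+):X\to\dd$.

\begin{lemma}\label{lem:proper}
The map $e$ is continuous. For each compact $\Omega\subset\dd$, some compact subset of $X$ meets every flowline in $e^{-1}(\Omega)$. In particular $e(X)$ is closed.
\end{lemma}
\begin{proof}
Nearby flowlines stay close for a long time, and all geodesics with endpoints in $\Omega$ meet a fixed ball. Both assertions now follow from the Morse lemma.
\end{proof}

\begin{definition}
Two flows on $M$ are \emph{compatible} if there are $k,\epsilon$ such that every path in $X$ made of at most three forward flow segments, each belonging to either flow, is a $(k,\epsilon)$-quasigeodesic.
\end{definition}

\begin{lemma}\label{lem:open}
A quasigeodesic flow $\Phi$ is compatible with every sufficiently close flow.
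\end{lemma}
\begin{proof}
Let the flowlines be $(k,\epsilon)$-quasigeodesics, and take $L$ from the local-to-global principle for $(k,\epsilon+2)$. If the second flow is close enough, then on each time interval of length $L$, every path of the given kind stays within distance $1$ of a flow segment of $\Phi$.
\end{proof}

\section{Main results}
This section contains the proofs of the four theorems. They use four propositions, which are stated when first needed and proved in Sections~\ref{sec:points}--\ref{sec:comparison}. Homology is singular with coefficients in $\bZ/2$, and $|c|$ is the support of a chain $c$.

\subsection{Essential points and pairs}
Let $u:W\to Z$ be a continuous map from a topological space to a finite-dimensional compact metric space. For closed $K\subset Z$, put
\[ V(K)=H_*\big(W,\,W\setminus u^{-1}(K)\big). \]
A chain $c$ in $W$ is a \emph{$K$-cycle} if $u(|\partial c|)$ misses $K$. It then has a class $[c]_K\in V(K)$, and if this class is nonzero then $u(|c|)$ meets $K$. For $K'\subset K$ there is a restriction map $V(K)\to V(K')$. Since chains have compact support,
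\begin{equation}\label{eq:cont}
V\Big(\bigcap_i K_i\Big)=\varinjlim V(K_i)\quad\text{whenever }K_1\supset K_2\supset\cdots.
\end{equation}
A point $z\in Z$ is \emph{essential} for $u$ if $V(z)\neq0$.

\begin{proposition}\label{prop:local}
If $V(K)\neq0$ then $K$ contains an essential point. If $W$ is path connected and $u$ is not constant, then there are uncountably many essential points.
\end{proposition}

Given a quasigeodesic flow $\Phi$, we use these definitions with $u=e^+:X\to S$, unless stated otherwise. This map is not constant, because $G$ has no fixed point in $S$. Each $g\in G$ induces isomorphisms $V(K)\to V(gK)$.

\begin{definition}
The set $\Lambda^+(\Phi)\subset\dd$ consists of the pairs $(\eta,\xi)$ with the following property. For every neighborhood $U$ of $\eta$ with $\xi\notin U$, there is a chain $c$ in $X$ such that
\begin{enumerate}
\item $e^+(|\partial c|)\subset U$,
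\item every $x\in|c|$ has $e^+(x)\in U$ or $e^-(x)\in U$, and
\item $[c]_\xi\neq0$.
\end{enumerate}
Writing $\Phi^{-1}$ for the reversed flow, we set
\[ \Lambda(\Phi)=\Lambda^+(\Phi)\cup\{(\eta,\xi):(\xi,\eta)\in\Lambda^+(\Phi^{-1})\}. \]
\end{definition}

One should picture $c$ as a piece of the unstable leaf of $\eta$ that crosses the stable leaf of $\xi$ in a homologically nontrivial way. The next lemma is our test for membership.

\begin{lemma}\label{lem:test}
Let $c$ be a $K$-cycle, let $(\eta,\xi)\in\dd$, and let $g_i\to\eta$. Suppose that $g_i^{-1}\xi\in K$ and $[c]_{g_i^{-1}\xi}\neq0$ for all $i$. Then $(\eta,\xi)\in\Lambda^+(\Phi)$.
\end{lemma}
\begin{proof}
Pass to a subsequence with $g_i^{-1}\to\zeta$. Then $g_i^{-1}\xi\to\zeta$, so $\zeta\in K$. By compactness of $|c|$, some open neighborhood $O$ of $\zeta$ misses $e^+(|\partial c|)$ and does not contain both endpoints of any point of $|c|$. Given $U$, we have $g_i(S\setminus O)\subset U$ for large $i$, and then $g_ic$ is the required chain.
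\end{proof}

\subsection{Shadowing}
Let $\Gamma$ be a directed graph whose edges are labelled by elements of $G$. A \emph{$\Gamma$-sequence} is a sequence of pairs $(g_i,v_i)$, where $g_i\in G$ and $v_i$ is a vertex, such that $g_i^{-1}g_{i+1}$ labels an edge from $v_i$ to $v_{i+1}$. Fix a proper geodesic space $Y$ on which $G$ acts properly and cocompactly by isometries, and a basepoint $o\in Y$.

\begin{proposition}\label{prop:coding}
For each quasigeodesic flow $\Phi$ there are constants $R,T$ and a finite labelled graph $\Gamma$ with the following properties. Each vertex $v$ carries disjoint compact sets $A_v,B_v\subset S$ and a $B_v$-cycle $c_v$, and:
\begin{enumerate}
\item Along a forward infinite $\Gamma$-sequence, the sets $g_iB_{v_i}$ decrease to a point $\xi$, the $g_i$ converge to $\xi$, and $[g_ic_{v_i}]_\xi\neq0$ for all $i$. Along a backward infinite one, the sets $g_iA_{v_i}$ decrease to a point $\eta$ as $i\to-\infty$, and $g_i\to\eta$.
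\item Every essential point is the limit of a $\Gamma$-sequence $(g_i,v_i)_{i\geq0}$ with $d(g_io,\rho(iT))\leq R$ for some geodesic ray $\rho$ and all $i$.
\item $\Lambda^+(\Phi)$ is the set of pairs of limits of bi-infinite $\Gamma$-sequences.
\end{enumerate}
\end{proposition}

A \emph{loop label} at $v$ is the product $w$ of the labels along a nontrivial closed path based at $v$. By following that path periodically, we see that $w$ has infinite order and that
\begin{equation}\label{eq:loop}
(w^-,w^+)\in\Lambda^+(\Phi)\cap(A_v\times B_v),\qquad w^mB_v\text{ decreases to }w^+.
\end{equation}

\begin{proposition}\label{prop:comparison}
Let $\Phi$ and $\Phi'$ be compatible, and let $c$ be a $K$-cycle for $\Phi$. For large $t$, the chain $c'=\Phi_t(c)$ is a $K$-cycle for $\Phi'$. Moreover, if $\xi\in K$ and $[c]_\xi\neq0$ for $\Phi$, then $[c']_\xi\neq0$ for $\Phi'$.
\end{proposition}

\begin{proof}[Proof of the Shadowing Theorem]
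It suffices to treat $\Lambda^+(\Phi)$. The same arguments apply to $\Phi^{-1}$, whose graph we add after reversing its edges and inverting its labels. Invariance under $G$ is clear, and (3) is part of Proposition~\ref{prop:coding}.

We check that $\Lambda^+(\Phi)$ is closed. If a bi-infinite $\Gamma$-sequence has limits $(\eta,\xi)$, then $g_i^{-1}(\eta,\xi)\in A_{v_i}\times B_{v_i}$. So each $g_io$ is uniformly close to a geodesic from $\eta$ to $\xi$. As the steps are bounded, the sequence also passes uniformly close to every point of this geodesic. Given a convergent sequence of pairs in $\Lambda^+(\Phi)$, we can therefore index the corresponding $\Gamma$-sequences so that $g_0$ lies in a finite set. A diagonal argument gives a limiting $\Gamma$-sequence, and the limiting pair lies in $g_iA_{v_i}\times g_iB_{v_i}$ for every $i$. Hence it is the pair of limits of this $\Gamma$-sequence.

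For (1), let $(\eta,\xi)\in\Lambda^+(\Phi)$, and take $U$ and $c$ as in the definition. Some $x\in|c|$ has $e^+(x)=\xi$, and then $e^-(x)\in U$. Since $U$ is arbitrarily small and $e(X)$ is closed, $(\eta,\xi)\in e(X)$.

For (2), by Lemma~\ref{lem:open} it is enough to show that $\Lambda^+(\Phi)\subset\Lambda^+(\Phi')$ whenever $\Phi$ and $\Phi'$ are compatible. Take a $\Gamma$-sequence with limits $(\eta,\xi)$. Some vertex $v$ occurs at infinitely many negative indices $i$. For these, $g_i^{-1}\xi\in B_v$ and $[c_v]_{g_i^{-1}\xi}\neq0$. Apply Proposition~\ref{prop:comparison} to $c_v$ with $K=B_v$, and then Lemma~\ref{lem:test} to $\Phi'$.

For (4), suppose that at each vertex $v$ all loop labels have the same attracting fixed point $\xi_v$. An essential point $\xi$ is the limit of a $\Gamma$-sequence, which visits some $v$ at times $i_0<i_1<\cdots$. Each $w=g_{i_0}^{-1}g_{i_j}$ with $j\geq1$ is a loop label, so $\xi_v\in wB_v$ by \eqref{eq:loop}. Thus $g_{i_0}\xi_v\in g_{i_j}B_v$ for all $j$, and $\xi=g_{i_0}\xi_v$. This allows only countably many essential points, contrary to Proposition~\ref{prop:local}.

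So some vertex $v$ has loop labels $g,h$ with $g^+\neq h^+$. After passing to powers, $gB_v$ and $hB_v$ are disjoint subsets of $B_v$, so $g$ and $h$ generate a free semigroup. Every nontrivial positive word in them is a loop label, and \eqref{eq:loop} completes the proof.
\end{proof}

\subsection{Dimension three}
In this subsection $M$ is a closed orientable hyperbolic 3-manifold. The space $P$ of flowlines of a quasigeodesic flow is a plane, on which $G$ acts preserving orientation (\cite[Theorem 3.12]{Calegari}, \cite[\S3.1]{Frankel18}). By Lemma~\ref{lem:proper}, $e$ induces a proper map $P\to\dd$. The following observation is from \cite{Frankel13}.

\begin{lemma}\label{lem:brouwer}
A nontrivial $g\in G$ fixes a point of $P$ if and only if the flow shadows $(g^-,g^+)$ or $(g^+,g^-)$.
\end{lemma}
\begin{proof}
A $g$-invariant flowline joins the fixed points of $g$. Conversely, the flowlines joining these points form a compact $g$-invariant subset of $P$. If it is nonempty, then $g$ has a fixed point by Brouwer's plane translation theorem \cite{Franks}.
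\end{proof}

So each closed geodesic counted by $\nu(L)$ is freely homotopic, up to orientation, to a closed orbit.

Now let $\Psi$ be quasigeodesic and pseudo-Anosov. We use the following standard facts; see \cite[\S2]{BFM}. The plane $P$ has transverse stable and unstable singular foliations with properly embedded leaves. An element that fixes $p\in P$ and preserves the half-leaves at $p$ has no other fixed point on them. Since $M$ is atoroidal, $\Psi$ is transitive \cite{Mosher92}, so its closed orbits are dense.

\begin{proposition}\label{prop:pA}
If $\Psi$ is quasigeodesic and pseudo-Anosov, then $\Lambda(\Psi)=e(X)$.
\end{proposition}
\begin{proof}
We know that $\Lambda(\Psi)$ is a closed subset of $e(X)$, so it is enough to treat a point $p\in P$ that represents a closed orbit. Choose $g\neq1$ that fixes $p$, preserves its half-leaves, and translates its flowline forward. Then $e^+=g^+$ on the stable leaf of $p$, and $e^-=g^-$ on its unstable leaf.

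Let $q\neq p$ lie on the unstable leaf. The orbit of $q$ under $\langle g\rangle$ is unbounded in $P$, while $e^{-1}(g^-,g^+)$ is compact and $g$-invariant. Hence $e^+(q)\neq g^+$.

Take two such points on different unstable half-leaves, and let $c$ be a path in $X$ joining their flowlines. The stable leaf of $p$ separates the two points, so the ends of $c$ lie in different components of $X\setminus(e^+)^{-1}(g^+)$. Thus $[c]_{g^+}\neq0$. Now apply Lemma~\ref{lem:test} with $K=\{g^+\}$ and $g_i=g^{-i}$.
\end{proof}

\begin{theorem}[{Barthelm\'e--Frankel--Mann \cite[Theorem 1.1, Proposition 1.2]{BFM}}]\label{thm:BFM}
Suppose that two transitive pseudo-Anosov flows on a closed hyperbolic 3-manifold have the same set of elements of $G$ acting with a fixed point on the orbit space. Then a homeomorphism isotopic to the identity takes the unoriented orbits of one to those of the other.
\end{theorem}

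\begin{proof}[Proof of the Uniqueness Theorem]
By the Shadowing Theorem, $\Lambda(\Psi_1)=\Lambda(\Psi_2)$. By Proposition~\ref{prop:pA} the two flows shadow the same geodesics, so by Lemma~\ref{lem:brouwer} the same elements of $G$ have fixed points in the two orbit spaces. Theorem~\ref{thm:BFM} applies.
\end{proof}

\subsection{Counting}
Assume the hypotheses of the Counting Theorem, and take $Y$ to be the universal cover of $M_0$.

\begin{proposition}\label{prop:cover}
Every point of $Y$ lies on a geodesic whose positive endpoint is essential for $e^+$ and whose negative endpoint is essential for $e^-$.
\end{proposition}

\begin{proof}[Proof of the Counting Theorem]
Apply Proposition~\ref{prop:coding} to $\Phi$ and to $\Phi^{-1}$, obtaining graphs $\Gamma^\pm$ and constants $R^\pm,T^\pm$. Let
\[ h^\pm=\limsup_{L\to\infty}\frac1L\log\#\{\text{loop labels $w$ of $\Gamma^\pm$ with }d(o,wo)\leq L\}. \]
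By \eqref{eq:loop}, the axes of all loop labels meet a fixed ball. A primitive closed geodesic of length at most $L$ has $O(L)$ lifts that meet this ball, and each lift is the axis of $O(L)$ elements with $d(o,wo)\leq L$. So the growth rate of $\nu$ is at least $\max(h^+,h^-)$. We will show that $h^++h^-\geq n-1$.

Fix $\epsilon>0$. For $L>0$ let $F^\pm_L$ be the set of elements $g_0^{-1}g_i$ with $i=\lfloor L/T^\pm\rfloor$, taken over all $\Gamma^\pm$-sequences as in Proposition~\ref{prop:coding}(2). Cut such a sequence at its last visit to $v_0$ up to time $i$, cross one edge, and repeat. This writes $g_0^{-1}g_i$ as a product of boundedly many edge labels and loop labels. A loop running from time $a$ to time $b$ has a label that moves $o$ by at most $(b-a)T^\pm+2R^\pm$. There are only polynomially many choices for the times, so
\[ \#F^\pm_L=O\big(e^{(h^\pm+\epsilon)L}\big). \]

For each $y\in Y$, choose a geodesic through $y$ as in Proposition~\ref{prop:cover}, and sequences as in Proposition~\ref{prop:coding}(2) converging to its two endpoints. Since $G$ is countable, there is a bounded set $D\subset Y$ of positive outer volume on which these sequences have fixed initial elements $u^+$ and $u^-$.

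Asymptotic rays in $Y$ do not move apart. So for $y\in D$, the two points at distance $L$ from $y$ on its geodesic lie within a uniform distance of $u^+g^+o$ and $u^-g^-o$, for some $g^\pm\in F_L^\pm$. By comparison with the hyperbolic plane, $y$ is within $O(e^{-L})$ of the segment from $u^-g^-o$ to $u^+g^+o$. Such a neighborhood of a segment meets $D$ in volume $O(e^{-(n-1)L})$. Therefore
\[ 0<\operatorname{vol}(D)=O\big(e^{(h^++h^-+2\epsilon-(n-1))L}\big) \]
for all large $L$, and the inequality follows.
\end{proof}

\subsection{Quotients}
The idea here is to lift a geodesic ray in $G/N$ to a family of quasigeodesics in $G$ and to find an essential endpoint. This endpoint persists when a closed detour is inserted far along the ray, and that rules out long undistorted loops in $G/N$.

A closed edge path $\ell:\bZ/L\to\mathcal G$ in a graph is \emph{18-bilipschitz} if $d(\ell(s),\ell(s'))$ is always at least $1/18$ of the cyclic distance from $s$ to $s'$.

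\begin{theorem}[{Hume--Mackay \cite[Proposition 5.1]{HM}}]\label{thm:HM}
A connected graph that is not hyperbolic contains arbitrarily long 18-bilipschitz cycles.
\end{theorem}

\begin{proof}[Proof of the Quotient Theorem]
Let $Q=G/N$. We may assume that $N$ and $Q$ are infinite, so that $G$ is non-elementary. The set of points of $S$ fixed by $N$ is closed and $G$-invariant, and is not all of $S$, so it is empty. Give $G$ a word metric and give $Q$ the quotient word metric, so that the projection is 1-Lipschitz.

\smallskip\noindent{\bf Lifting paths.}
Let $E$ be a contractible free $N$-complex with finitely many orbits of cells in each dimension. Then $G$ acts freely on $G\times_NE=\bigsqcup_{q\in Q}E_q$, and each $E_q$ is a copy of $E$ with stabilizer $N$. For each ordered pair of adjacent vertices $q,q'$ of $Q$, choose a cellular map $f_{q,q'}:E_q\to E_{q'}$, so that the family of maps is $G$-equivariant. This is possible because the $E_q$ are contractible and $N$ acts freely. Also choose an equivariant function $\lambda:\bigsqcup E_q\to G$ that is constant on open cells and takes $E_q$ into the coset $q$.

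Given an edge path $(q_i)$ in $Q$ and $x_0\in E_{q_0}$, put $x_{i+1}=f_{q_i,q_{i+1}}(x_i)$. We call $(\lambda(x_i))$ the \emph{lift} of the path from $x_0$. It projects to $(q_i)$. Lifts from the $j$-skeleton have steps bounded in terms of $j$, since this skeleton has finitely many orbits of cells. So the lifts of geodesics from a fixed skeleton are uniform quasigeodesics.

Fix a geodesic ray $(\gamma_t)_{t\geq0}$ in $Q$. Write $E_t=E_{\gamma_t}$, and let $f^t:E_0\to E_t$ be the composition of the maps along the ray. Let $e_t:E_t\to S$ send a point to the endpoint of the lift of $(\gamma_i)_{i\geq t}$ from it. If two points of a finite subcomplex are close enough, then at a given large time their images lie in a common closed cell, so their lifts are within a distance that depends only on the dimension. By the Morse lemma, $e_t$ is continuous. It is $N$-equivariant, and hence not constant.

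The $e_t$ combine to give a map from the mapping telescope of $E_0\to E_1\to\cdots$ to $S$. By Proposition~\ref{prop:local} this map has an essential point $\xi$. Push a representing chain down the telescope and discard an initial piece of the ray. We obtain a chain $c$ in the $j$-skeleton of $E_0$, for some $j$, such that $\xi\notin e_0(|\partial c|)$ and
\begin{equation}\label{eq:persist}
[f^tc]\neq0\ \text{ in }H_*\big(E_t,E_t\setminus e_t^{-1}(\xi)\big)\quad\text{for all }t.
\end{equation}
In particular, the lift $a_0$ of the ray from some point of $|c|$ converges to $\xi$.

\smallskip\noindent{\bf Inserting a loop.}
Suppose that $Q$ is not hyperbolic. Let $\ell$ be an 18-bilipschitz cycle of large length $L$, translated so that $\ell(0)=\gamma_t$ with $t$ large. Choose $k\geq18$ bounding the steps of lifts from the $j$-skeleton. Such lifts are $(k,0)$-quasigeodesics along the ray, and along any arc of $\ell$ of length at most $L/2$.

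By hyperbolicity and the Morse lemma there is $D=D(k)$ with the following property. For each $m$ there is $R$ such that, if two $(k,0)$-quasigeodesics in $G$ start at the same point and contain points whose Gromov product there exceeds $R$, then the first $m$ steps of each lie within $D$ of the other. Fix an integer $m>36D$ and the corresponding $R$, and assume that $L\geq72(m+D)$ and $t\geq m$.

Four paths leave $\gamma_t$: the forward and backward parts $\gamma^\pm$ of the ray, and the two halves $\ell^\pm$ of the cycle. Call two of them \emph{parallel} if the first $m$ steps of each lie within $D$ of the other.

A half of $\ell$ cannot be parallel to both $\gamma^+$ and $\gamma^-$. Otherwise its $m$th point would be within $D$ of points $\gamma_{t+s}$ and $\gamma_{t-s'}$ with $s,s'\geq m/18-D$. Then $s+s'\leq2D$ would give $m\leq36D$.

Likewise, neither of $\gamma^\pm$ is parallel to both halves of $\ell$. Otherwise its $m$th point would be within $D$ of points $\ell(s)$ and $\ell(-s')$ with $m-D\leq s,s'\leq18(m+D)$. Then $(s+s')/18\leq2D$ would give $m\leq19D$.

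It follows that, after reversing $\ell$ if necessary, the outgoing half $\ell^+$ is not parallel to $\gamma^-$ and the returning half $\ell^-$ is not parallel to $\gamma^+$. Let $\gamma'$ be the path that follows the ray to $\gamma_t$, goes once around $\ell$, and continues along the ray. At each of its two corners, a lift of $\gamma'$ from the $j$-skeleton has Gromov products at most $R$ between the two adjoining arcs of length up to $L/2$. So the lift is a $(k,2R)$-quasigeodesic on intervals of length $L/2$. By the local-to-global principle, for large $L$ it is a $(k',\epsilon')$-quasigeodesic, where $k'$ and $\epsilon'$ do not depend on $L$ or $t$.

\smallskip\noindent{\bf The endpoint persists.}
Let $h:E_t\to E_t$ be the composition of the maps around $\ell$. It is $N$-equivariant, so there is an $N$-equivariant cellular homotopy $h_s$ from the identity to $h$. On the $j$-skeleton, $d(\lambda(x),\lambda(h_sx))$ is bounded. The bound depends on the cycle, but can be taken independent of $t$, because all our placements of the cycle are translates of it or of its reverse.

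Let $x\in|\partial c|$. Follow the lift of the ray from $x$ up to time $t$, jump from $f^tx$ to $h_sf^tx$, and continue by the lift from there. This sequence projects to a geodesic and has bounded steps, so it is a quasigeodesic with constants independent of $x$, $s$ and $t$. Its endpoint $e_t(h_sf^tx)$ therefore converges uniformly to $e_0(x)$ as $t\to\infty$.

Thus, with the cycle fixed and $t$ large enough, the homotopy keeps $f^t(\partial c)$ away from $e_t^{-1}(\xi)$. By \eqref{eq:persist}, the chain $hf^tc$ has nonzero class as well, so it meets $e_t^{-1}(\xi)$. In other words, the lift $a$ of $\gamma'$ from some point of $|c|$ converges to $\xi$.

The quasigeodesic rays $a$ and $a_0$ start in the finite set $\lambda(|c|)$ and have the same endpoint. So $a$ lies within a distance $D'$ of $a_0$ that is independent of $L$ and $t$. The points $a(t)$ and $a(t+L)$ both project to $\gamma_t$. Each is therefore within $D'$ of a point $a_0(t')$ with $|t'-t|\leq D'$, and so
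\[ L/k'-\epsilon'\leq d\big(a(t),a(t+L)\big)\leq2D'+2kD'. \]
This bounds $L$, contradicting Theorem~\ref{thm:HM}.
\end{proof}

\section{Essential points}\label{sec:points}
\subsection{Localization}
\begin{proof}[Proof of Proposition~\ref{prop:local}]
Suppose that $K$ contains no essential point. We show that $V(K)=0$ by induction on the topological dimension of $K$, starting from $V(\emptyset)=0$.

Let $a\in V(K)$. By \eqref{eq:cont}, each point of $K$ has a closed neighborhood in $K$ on which $a$ restricts to zero. So we can cover $K$ by relatively open sets $U_1,\dots,U_r$ such that $a$ vanishes on each $\overline{U_i}$ and each frontier $\partial U_i$ has dimension less than $\dim K$. Put
\[ K_i=\overline{U_i}\setminus(U_1\cup\dots\cup U_{i-1}),\qquad J_i=K_1\cup\dots\cup K_i. \]
The set $K_i\cap J_{i-1}$ lies in $\partial U_1\cup\dots\cup\partial U_{i-1}$, so it has smaller dimension than $K$. By induction, $V(K_i\cap J_{i-1})=0$. The Mayer--Vietoris sequence of the two open sets $W\setminus u^{-1}(J_{i-1})$ and $W\setminus u^{-1}(K_i)$ now shows that
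\[ V(J_i)\to V(J_{i-1})\oplus V(K_i) \]
is injective. Hence $a$ vanishes on each $J_i$ in turn, and $J_r=K$.

For the second statement, choose $x,x'\in W$ with $u(x)\neq u(x')$. For $0<r<d(u(x),u(x'))$, let $K_r$ be the metric sphere of radius $r$ about $u(x)$. The set $u^{-1}(K_r)$ separates $x$ from $x'$, so a path joining them has nonzero class in $V(K_r)$. Each of the disjoint sets $K_r$ therefore contains an essential point.
\end{proof}

\subsection{Essential geodesics through a point}
\begin{proof}[Proof of Proposition~\ref{prop:cover}]
Fix $y\in Y$, and let $\Sigma\subset\dd$ be the compact set of geodesics through $y$. Define $q:\dd\times\bR\to Y$ by parametrizing each geodesic by arc length, with time $0$ at its point nearest to $y$. Then $q^{-1}(y)=\Sigma\times\{0\}$.

Lift $f$ to $\tilde f:X\to Y$, and let $\sigma(x)$ be the point of the geodesic $e(x)$ nearest to $\tilde f(x)$. We can write $\sigma(x)=q(e(x),\tau(x))$ with $\tau:X\to\bR$ continuous. The map $\sigma$ is equivariant, so it covers a map $M\to M_0$ homotopic to $f$. This map is onto on $H_n$ and bijective on $\pi_1$. By excision,
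\[ \sigma_*:H_n\big(X,X\setminus\sigma^{-1}(y)\big)\to H_n\big(Y,Y\setminus\{y\}\big) \]
is nonzero. As a map of pairs, $\sigma$ factors through
\[ e\times\mathrm{id}:\big(X,X\setminus e^{-1}(\Sigma)\big)\times(\bR,\bR\setminus\{0\})\to\big(\dd,\dd\setminus\Sigma\big)\times(\bR,\bR\setminus\{0\}). \]
By the K\"unneth formula and excision, $e$ induces a nonzero map
\[ H_*\big(X,X\setminus e^{-1}(\Sigma)\big)\to H_*\big(S\times S,(S\times S)\setminus\Sigma\big). \]

Now $e$ is the diagonal $X\to X\times X$ followed by $u=e^-\times e^+:X\times X\to S\times S$. So the group $V(\Sigma)$ of the map $u$ is nonzero. By Proposition~\ref{prop:local}, some $(\eta,\xi)\in\Sigma$ is essential for $u$. By the K\"unneth formula, the group of $u$ at this point is the tensor product of the group of $e^-$ at $\eta$ and the group of $e^+$ at $\xi$. Both factors are therefore nonzero.
\end{proof}

\section{The finite graph}\label{sec:graph}
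In this section we prove Proposition~\ref{prop:coding}. A geodesic is described by a sequence of boxes drawn from a finite list, and we show that only finitely many homology classes can pass through each box.

\subsection{Boxes}
\begin{definition}
A \emph{box} is a triple $b=(A,B,C)$ of nonempty compact subsets of $S$ with $B\subset\operatorname{int}C$, $A\cap C=\emptyset$ and $A\cup B\neq S$. A sequence of pairs $(g_i,b_i)$, with $g_i\in G$ and $b_i=(A_i,B_i,C_i)$, is \emph{nested} if for all $i$,
\[ g_{i+1}(S\setminus A_{i+1})\subset g_iB_i. \]
\end{definition}

An equivalent condition is $g_i(S\setminus B_i)\subset g_{i+1}A_{i+1}$. It implies that $g_{i+1}C_{i+1}\subset g_iB_i$ and $g_iA_i\subset g_{i+1}A_{i+1}$.

\begin{lemma}\label{lem:shrink}
Consider a nested sequence that uses finitely many boxes. If it is forward infinite, then the sets $g_iB_i$ decrease to a point $\xi$ and $g_i\to\xi$. If it is backward infinite, then the sets $g_iA_i$ decrease to a point $\eta$ and $g_i\to\eta$ as $i\to-\infty$.
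\end{lemma}
\begin{proof}
The sets $g_i(S\setminus A_i)$ decrease strictly, so each element of $G$ occurs only finitely often. Any subsequence has a further subsequence along which the box is a constant $(A,B,C)$, $g_i\to\zeta$, and $g_i^{-1}\to\zeta'$. For $i>0$, the map $g_i^{-1}$ takes the infinite set $S\setminus g_0B_0$ into $A$. Hence $\zeta'\in A$, and $g_iB\to\zeta$. The sets $g_iB_i$ are nested, so they decrease to $\zeta$, and $\zeta$ does not depend on the subsequence. The backward case is the same with $A$ and $B$ exchanged.
\end{proof}

Choose $R$ so that $Go$ is $R$-dense in $Y$.

\begin{lemma}\label{lem:boxes}
There are a finite set $\mathcal B$ of boxes and a constant $T$ with the following property. Let $\rho$ be a geodesic in $Y$ from $\eta$ to $\xi$, and choose $g_i$ with $d(g_io,\rho(iT))\leq R$ for $i\in\bZ$. Then there are $b_i\in\mathcal B$ such that $(g_i,b_i)$ is nested, $\eta\in\operatorname{int}g_iA_i$, and $\xi\in g_iB_i$.
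\end{lemma}
\begin{proof}
The endpoint pairs of geodesics that pass within $R$ of $o$ lie in a compact subset of $\dd$. Choose $r>0$ so that the two points of any such pair are more than $10r$ apart, and so that no two closed balls of radius $2r$ cover $S$. Fix a finite $r$-dense subset of $S$. For each two of its points $\zeta^-,\zeta^+$ that are more than $8r$ apart, form the box in which $A$ is the closed $2r$-ball about $\zeta^-$, and $B$ and $C$ are the closed balls of radius $2r$ and $3r$ about $\zeta^+$.

Take $b_i$ with $\zeta^-$ within $r$ of $g_i^{-1}\eta$ and $\zeta^+$ within $r$ of $g_i^{-1}\xi$. Put $h=g_i^{-1}g_{i+1}$. As $T\to\infty$, the element $h$ becomes uniformly close to $g_i^{-1}\xi$ in $G\cup S$, and $h^{-1}$ becomes uniformly close to $g_{i+1}^{-1}\eta$. By the convergence property, for large $T$ the map $h$ takes the complement of the $r$-ball about $g_{i+1}^{-1}\eta$ into the $r$-ball about $g_i^{-1}\xi$. This gives nestedness.
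\end{proof}

\subsection{Finiteness}
A chain $c$ in $X$ is \emph{adapted} to the box $(A,B,C)$ if it is a $C$-cycle and every $x\in|c|$ with $e^+(x)\in C$ has $e^-(x)\in A$.

\begin{lemma}\label{lem:finite}
The chains adapted to $(A,B,C)$ represent only finitely many classes in $V(B)$.
\end{lemma}
\begin{proof}
By Lemma~\ref{lem:proper}, there is a compactly supported continuous function $\varphi\geq0$ on $X$ that is positive somewhere on each flowline in $e^{-1}(A\times C)$. Let $O$ be the open union of all flowlines on which $\varphi$ is positive somewhere. For $x\in O$, put
\[ \tau(x)=\frac{\int t\,\varphi(\Phi_tx)\,dt}{\int\varphi(\Phi_tx)\,dt},\qquad r(x)=\Phi_{\tau(x)}(x). \]
A flowline meets the support of $\varphi$ only during a time interval of uniformly bounded length. So $r$ is continuous and has image in a compact set $D$. It is homotopic to the inclusion of $O$ along flowlines, and this homotopy preserves $e^+$.

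Let $c$ be adapted. Then $|c|$ is covered by the open sets $O$ and $X\setminus(e^+)^{-1}(C)$. After subdividing $c$ and discarding the simplices that lie in the second set, we may assume that $|c|\subset O$. Then $r(c)$ represents $[c]_B$. It is supported in $D$, and its boundary is supported in the compact set
\[ D'=D\setminus(e^+)^{-1}(\operatorname{int}C), \]
which misses the closed set $(e^+)^{-1}(B)$. A fine enough triangulation of $X$ has finite subcomplexes $L'\subset L$ with $D\subset L$, $D'\subset L'$, and $L'$ disjoint from $(e^+)^{-1}(B)$. So $[c]_B$ lies in the image of the finite group $H_*(L,L')$.
\end{proof}

\subsection{Coding}
\begin{construction}
A vertex of $\Gamma$ is a pair $v=(b_v,a_v)$, where $b_v=(A_v,B_v,C_v)\in\mathcal B$, and $a_v\in V(B_v)$ is a nonzero class represented by an adapted chain $c_v$. There is an edge from $v$ to $v'$ with label $h$ whenever
\[ d(o,ho)\leq T+2R,\qquad h(S\setminus A_{v'})\subset B_v,\qquad a_v|_{hB_{v'}}=h\,a_{v'}. \]
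This graph is finite by Lemma~\ref{lem:finite}.
\end{construction}

\begin{proof}[Proof of Proposition~\ref{prop:coding}]
A $\Gamma$-sequence gives a nested sequence of boxes, so Lemma~\ref{lem:shrink} provides the limits in (1). For $j\geq i$, the class $g_ia_{v_i}$ restricts on $g_jB_{v_j}$ to $g_ja_{v_j}\neq0$. By \eqref{eq:cont} its restriction to $\xi$ is nonzero. This proves (1).

For (2) and (3), take a geodesic from $\eta$ to $\xi$ and a nested sequence $(g_i,b_i)$ as in Lemma~\ref{lem:boxes}. Suppose that $c$ is a chain with $[c]_\xi\neq0$, and that $g_i^{-1}c$ is adapted to $b_i$ for all $i\geq i_0$. Then the pairs
\[ v_i=\big(b_i,[g_i^{-1}c]_{B_i}\big) \]
are vertices, because $g_i^{-1}\xi\in B_i$, and $(g_i,v_i)_{i\geq i_0}$ is a $\Gamma$-sequence. It remains to find suitable chains.

If $\xi$ is essential, choose any $\eta\neq\xi$ and any $c$ with $[c]_\xi\neq0$. Some neighborhood $O$ of $\xi$ misses $e^+(|\partial c|)$ and does not contain both endpoints of any point of $|c|$. For large $i$ we have $g_{i-1}B_{i-1}\subset O$, and hence $g_iC_i\subset O$ and $S\setminus O\subset g_iA_i$. So $g_i^{-1}c$ is adapted to $b_i$. This proves (2).

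If $(\eta,\xi)\in\Lambda^+(\Phi)$ and $m\geq0$, let $c$ be a chain given by the definition of $\Lambda^+(\Phi)$ for $U=g_{-m}A_{-m}$. For $i\geq-m$, the set $U$ lies in $g_iA_i$ and so misses $g_iC_i$. Hence $g_i^{-1}c$ is adapted to $b_i$. We obtain $\Gamma$-sequences starting at every negative index, all with the same elements $g_i$. Since $\Gamma$ is finite, a diagonal argument produces a bi-infinite one, and its limits are $\eta$ and $\xi$.

Conversely, take a bi-infinite $\Gamma$-sequence with limits $\eta\in g_0A_{v_0}$ and $\xi\in g_0B_{v_0}$. Some vertex $v$ occurs at infinitely many negative indices. By (1), Lemma~\ref{lem:test} applies to $c_v$ with $K=B_v$, so $(\eta,\xi)\in\Lambda^+(\Phi)$.
\end{proof}

\section{Comparing flows}\label{sec:comparison}
\begin{proof}[Proof of Proposition~\ref{prop:comparison}]
We use primes for objects associated with $\Phi'$. Consider a ray that starts at $x\in|\partial c|$, follows $\Phi$ for time $t$, and then either follows $\Phi'$ forever, or follows $\Phi'$ for a finite time and $\Phi$ forever after. By compatibility these rays are uniform quasigeodesics. So as $t\to\infty$, their endpoints converge uniformly to $e^+(x)$, which lies in a compact set disjoint from $K$. Fix $t$ so large that none of these endpoints is in $K$, and put $c'=\Phi_t(c)$.

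The rays of the first kind show that $c'$ is a $K$-cycle for $\Phi'$. The rays of the second kind show that $\Phi'_s(c')$ is a $K$-cycle for $\Phi$ for every $s\geq0$. Since $\Phi$ preserves $e^+$, it follows that for $\xi\in K$ and $s\geq0$,
\begin{equation}\label{eq:homologous}
[\Phi'_s(c')]_\xi=[c']_\xi=[c]_\xi\quad\text{in }V(\xi).
\end{equation}

Suppose that $c'$ represents zero in $V'(\xi)$. Then $c'=\partial b+z$ for some chains $b,z$ with $\xi\notin(e')^+(|z|)$. By compatibility again, $e^+(\Phi'_sx)$ converges to $(e')^+(x)$ as $s\to\infty$, uniformly for $x\in|z|$. So $\xi\notin e^+(|\Phi'_s(z)|)$ for large $s$. The chain
\[ \Phi'_s(c')=\partial\Phi'_s(b)+\Phi'_s(z) \]
then represents zero in $V(\xi)$, and \eqref{eq:homologous} gives $[c]_\xi=0$.
\end{proof}

\begin{thebibliography}{99}
\bibitem{BFM} T. Barthelm\'e, S. Frankel and K. Mann, \emph{Orbit equivalences of pseudo-Anosov flows on 3-manifolds}, Invent. Math. (2025); arXiv:2211.10505.
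\bibitem{BH} M. Bridson and A. Haefliger, \emph{Metric spaces of non-positive curvature}, Springer, 1999.
\bibitem{Calegari} D. Calegari, \emph{Universal circles for quasigeodesic flows}, Geom. Topol. \textbf{10} (2006), 2271--2298.
\bibitem{Conley} C. Conley, \emph{Isolated invariant sets and the Morse index}, CBMS Regional Conf. Ser. Math. 38, AMS, 1978.
\bibitem{CDP} M. Coornaert, T. Delzant and A. Papadopoulos, \emph{G\'eom\'etrie et th\'eorie des groupes}, Lecture Notes in Math. 1441, Springer, 1990.
\bibitem{CP} M. Coornaert and A. Papadopoulos, \emph{Symbolic dynamics and hyperbolic groups}, Lecture Notes in Math. 1539, Springer, 1993.
\bibitem{FM} S. Fenley and L. Mosher, \emph{Quasigeodesic flows in hyperbolic 3-manifolds}, Topology \textbf{40} (2001), 503--537.
\bibitem{Frankel13} S. Frankel, \emph{Quasigeodesic flows and M\"obius-like groups}, J. Differential Geom. \textbf{93} (2013), 401--429; arXiv:1112.3772.
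\bibitem{Frankel18} S. Frankel, \emph{Coarse hyperbolicity and closed orbits for quasigeodesic flows}, Ann. of Math. \textbf{188} (2018), 1--48.
\bibitem{FL} S. Frankel and M. Landry, \emph{From quasigeodesic to pseudo-Anosov flows}, arXiv:2510.02217.
\bibitem{Franks} J. Franks, \emph{A new proof of the Brouwer plane translation theorem}, Ergodic Theory Dynam. Systems \textbf{12} (1992), 217--226.
\bibitem{Handel} M. Handel, \emph{Global shadowing of pseudo-Anosov homeomorphisms}, Ergodic Theory Dynam. Systems \textbf{5} (1985), 373--377.
\bibitem{HM} D. Hume and J. Mackay, \emph{Poorly connected groups}, Proc. Amer. Math. Soc. \textbf{148} (2020), 4653--4664.
\bibitem{IMM} G. Italiano, B. Martelli and M. Migliorini, \emph{Hyperbolic 5-manifolds that fiber over $S^1$}, Invent. Math. \textbf{231} (2023), 1--38.
\bibitem{KB} I. Kapovich and N. Benakli, \emph{Boundaries of hyperbolic groups}, Contemp. Math. \textbf{296} (2002), 39--93.
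\bibitem{LIP} C. Llosa Isenrich and P. Py, \emph{Groups with exotic finiteness properties and complex Morse theory}, preprint, 2023.
\bibitem{Mosher92} L. Mosher, \emph{Dynamical systems and the homology norm of a 3-manifold, I}, Duke Math. J. \textbf{65} (1992), 449--500.
\bibitem{Mosher96} L. Mosher, \emph{Hyperbolic extensions of groups}, J. Pure Appl. Algebra \textbf{110} (1996), 305--314.
\bibitem{Rips} E. Rips, \emph{Subgroups of small cancellation groups}, Bull. London Math. Soc. \textbf{14} (1982), 45--47.
\bibitem{Wilder} R. L. Wilder, \emph{Topology of manifolds}, Amer. Math. Soc. Colloq. Publ. 32, 1949.
\end{thebibliography}

\end{document}
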